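\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumerate,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}
\newcommand{\mcl}{\mathcal}
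\newcommand{\pr}{\mathsf p}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{#1}}}

\title{Conformal welding and mating of trees for mismatched SLE and Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum zipper and the mating of trees theorem reconstruct a $\gamma$-Liouville quantum gravity surface, decorated by an independent SLE$_\kappa$, under the assumption that $\kappa\in\{\gamma^2,16/\gamma^2\}$. We prove both reconstruction statements without this assumption. For all $\gamma\in(0,2]$ and $\kappa\in(0,4]$, the curve carries a length measure which can be computed from the surface on either side of it, and welding the two sides by this length recovers the decorated surface. For all $\gamma\in(0,2)$ and $\kappa>4$, a quantum sphere decorated by a space-filling SLE$_\kappa$ is determined by a continuous excursion in the quadrant. This answers the welding half of a problem of Gwynne, Holden and Sun.

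We also find a rigidity which is absent in the matched case. If $\kappa<4$ and $\kappa\ne\gamma^2$, then an arc of the interface on the left surface, however short, fits the right surface in exactly one place.
\end{abstract}

\tableofcontents

\section{Introduction}

Liouville quantum gravity (LQG) with parameter $\gamma$ is a model of random surface, and the Schramm--Loewner evolution (SLE$_\kappa$) is a model of random curve. Together they describe, or are expected to describe, the scaling limits of random planar maps carrying statistical mechanics models (see \cite{BP,GHS} and references therein).

Most of what is known about an LQG surface decorated by an independent SLE rests on two theorems. Sheffield's \emph{quantum zipper} \cite{She16} says that an SLE$_{\gamma^2}$ cuts a suitable $\gamma$-LQG surface into two independent surfaces, and that the original is recovered by welding these according to boundary length; the case $\gamma=2$ is treated in \cite{HP}. The \emph{mating of trees} theorem of Duplantier, Miller and Sheffield \cite{DMS,MS19} says that the boundary lengths of a space-filling SLE$_{16/\gamma^2}$ form a Brownian process, and that this process determines the surface and the curve.

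Both theorems need the parameters to be \textbf{matched}, that is, $\kappa\in\{\gamma^2,16/\gamma^2\}$. Mismatched pairs arise as soon as a planar map carries more than one model. For instance, uniform meanders conjecturally lead to SLE$_8$ on a surface with $\gamma\neq\sqrt2$ \cite{BGS}. Gwynne, Holden and Sun \cite[Problem 6.8]{GHS} asked for a version of the welding and cutting results of \cite{She16,DMS} in the mismatched case. Ang and Gwynne \cite{AG} obtained a \emph{cutting} theorem: the pieces are conditionally independent given an infinitesimal neighborhood of the curve and the boundary, decorated by auxiliary fields. That neighborhood records how the pieces are attached. To our knowledge, the \emph{welding} question, whether the attachment can be recovered from the pieces alone, has remained open. Let us introduce the length which will be used to answer it.

\medskip

Fix $\gamma\in(0,2]$ and $\kappa\in(0,4]$, and set
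\begin{equation}\label{eq:param}
Q:=\frac2\gamma+\frac\gamma2,\qquad d:=1+\frac\kappa8,\qquad \alpha:=Q-\sqrt{Q^2-2d},\qquad\text{so that}\qquad \alpha Q-\frac{\alpha^2}2=d.
\end{equation}
Since $Q\ge2$ and $d\le3/2$, we have $\alpha\le1$, and hence $\alpha^2<d$. Moreover, $\alpha=\gamma/2$ if and only if $\kappa=\gamma^2$. Let $h$ be a variant of the Gaussian free field (GFF), with circle averages $h_\ep$, and let $m$ be the $d$-dimensional Minkowski content of an independent SLE$_\kappa$-type curve. The \textbf{quantum length} of the curve is the Gaussian multiplicative chaos
\begin{equation}\label{eq:nu}
\nu(\dd z)=\nu_h(\dd z):=\lim_{\ep\to0}\ep^{\alpha^2/2}e^{\alpha h_\ep(z)}\,m(\dd z).
\end{equation}
For $\kappa=\gamma^2$, this is a constant multiple of the length used in the quantum zipper, by work of Benoist \cite{Ben} and of Powell and Sep\'ulveda \cite{PS}. Formula \eqref{eq:nu} involves the Euclidean shape of the curve and the field on both sides of it. Neither is available once the surface has been cut. We will show that $\nu$ nevertheless plays the role of boundary length for every pair of parameters.

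\subsection{Main results: the pieces determine the SLE and the LQG}

Let $h^\circ$ be the \textbf{lateral part} of a free-boundary GFF on $\HH$, obtained by subtracting its averages over the semicircles centered at $0$. We say that $h$ is \textbf{admissible} if $h=h^\circ+g$, where $g$ is a random continuous function on $\HH$, independent of $h^\circ$, such that a.s.
\begin{equation}\label{eq:adm}
\limsup_{z\to0}\frac{g(z)}{\log(1/|z|)}<Q.
\end{equation}
Examples are the free-boundary GFF and the $a$-quantum wedges of \cite{She16} with $a<Q$. Let $\eta$ be an independent chordal SLE$_\kappa$ in $\HH$ from $0$ to $\infty$. For $q\in\{L,R\}$, let $\HH^q$ be the left or right component of $\HH\setminus\eta$, and let $\mcl W^q$ be the $\gamma$-LQG surface $(\HH^q,h,0,\infty)$; see Definition~\ref{def:surface}.

\begin{thm}\label{thm:weld}
Let $\gamma\in(0,2]$ and $\kappa\in(0,4]$, and let $h$ be admissible. Almost surely, the following assertions hold.
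\begin{enumerate}
\item The measure $\nu$ has no atoms, and $0<\nu(\eta([s,t]))<\infty$ whenever $0\le s<t<\infty$.
\item For each $q\in\{L,R\}$, the surface $\mcl W^q$ determines $\nu$, viewed as a measure on its boundary.
\item The pair $(\mcl W^L,\mcl W^R)$ determines the curve-decorated surface $(\HH,h,0,\infty,\eta)$, which is the unique conformal welding of $\mcl W^L$ and $\mcl W^R$ according to $\nu$-length from $0$.
\end{enumerate}
\end{thm}

The welding in Theorem~\ref{thm:weld} uses the marked point $0$ to line up the two sides. In the quantum zipper some such marker is indispensable, since the two sides are independent. Our second result shows that in the mismatched case the sides line themselves up.

Let $\phi^q:\HH^q\to\HH$ be a conformal map fixing $0$ and $\infty$, and define the increasing functions
\begin{equation}\label{eq:F}
N(t):=\nu(\eta([0,t])),\qquad \Omega^q(t):=|\phi^q(\eta(t))|,\qquad F^q:=\Omega^q\circ N^{-1}.
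\end{equation}
The Stieltjes measure $\dd F^q$ is the harmonic measure on side $q$ of the curve, in the length coordinate. By Theorem~\ref{thm:weld}, $\mcl W^q$ determines $F^q$ up to a constant factor. We say that an increasing function $F$ has \textbf{exponent $a$ at $x$} if $\log(F(x+r)-F(x))/\log r\to a$ as $r\downarrow0$.

\begin{thm}\label{thm:rigid}
In the setting of Theorem~\ref{thm:weld}, assume that $\kappa<4$ and $\kappa\ne\gamma^2$, and let
\[
A:=\frac{4+\kappa}{(4-\kappa)\,\alpha Q}.
\]
Almost surely, simultaneously for all $s\in\R$ and all non-empty open intervals $I$ such that $I$ and $I+s$ are contained in $(0,N(\infty))$,
\begin{equation}\label{eq:test}
\text{$F^R$ has exponent $A$ at $x+s$ for $\dd F^L$-a.e.\ $x\in I$}\qquad\Longleftrightarrow\qquad s=0.
\end{equation}
\end{thm}

Thus, if we are shown $\dd F^L$ on an interval whose position has been forgotten, we can find the matching interval on the right surface. The independence in the quantum zipper therefore fails as badly as possible.

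\begin{cor}\label{cor:sing}
In the setting of Theorem~\ref{thm:rigid}, the law of $(\mcl W^L,\mcl W^R)$ is singular with respect to the product of its marginals.
\end{cor}

We now turn to space-filling curves, whose parameter we denote by $\kappa'>4$. The left and right outer boundaries of such a curve are SLE$_\kappa$-type curves with $\kappa=16/\kappa'$, so their quantum length is defined by \eqref{eq:param} and \eqref{eq:nu}.

\begin{thm}\label{thm:mating}
Let $\gamma\in(0,2)$ and $\kappa'>4$. Let $(\C,h,\infty)$ be a unit area $\gamma$-quantum sphere. Let $\eta$ be an independent whole-plane space-filling SLE$_{\kappa'}$, parametrized on $[0,1]$ by $\gamma$-LQG area. Let $L_t$ and $R_t$ be the quantum lengths of the left and right outer boundaries of $\eta([0,t])$, as defined in Section~\ref{sec:mating}. Almost surely:
\begin{enumerate}
\item $Z=(L,R)$ is continuous on $[0,1]$, satisfies $Z_0=Z_1=0$, and lies in $(0,\infty)^2$ at all other times;
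\item $Z$ determines the curve-decorated surface $(\C,h,\infty,\eta)$.
\end{enumerate}
\end{thm}

Adding a constant $C$ to $h$ multiplies areas by $e^{\gamma C}$ and lengths by $e^{\alpha C}$. The scaling exponent of $Z$ is therefore $\alpha/\gamma$, which takes the Brownian value $1/2$ only in the matched case. As $\gamma\to0$ it tends to $d/2$, the exponent in the Euclidean mating of trees of Holden and Sun \cite{HS}.

\begin{remark}
Our results concern reconstruction. We do not describe the laws of $\mcl W^q$ or of $Z$ explicitly. We also do not treat ordinary SLE$_\kappa$ with $\kappa\in(4,8)$, or the case $\kappa=4$ of Theorem~\ref{thm:rigid}.
\end{remark}

\subsection{Proof strategy and intermediate results: lengths and harmonic measures seen from one side}

\noindent\underline{\emph{Welding} (Section~\ref{sec:weld}).} For $\beta>\alpha$, we integrate the exponential of $\beta$ times a conformally defined average of the field against hyperbolic area. This gives a measure intrinsic to $\mcl W^q$. It blows up along the curve as $\beta\downarrow\alpha$, and Proposition~\ref{prop:residue} identifies the residue as a multiple of $\nu$. Here we adapt the method by which Powell and Sep\'ulveda \cite{PS} reproved the equality of left and right lengths in the matched case. Both the approximation of $m$ and the idea of varying the chaos parameter along with it are theirs. The additional observation is that one gets an intrinsic quantity for every $Q$, with no need to identify it with a boundary chaos.

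\step{Rigidity} (Section~\ref{sec:rigid}). We compute the exponent of $F^R$ at two kinds of points: those typical for length, and those typical for the harmonic measure on the \emph{left}. For this we place an auxiliary matched field on the same curve, where the two sides are independent, and transfer the information from one field to the other. Using quantum gravity to compute harmonic measure exponents goes back to the physics work of Duplantier \cite{Dup}. The two exponents coincide exactly when $\kappa=\gamma^2$ (Proposition~\ref{prop:exponents}). Otherwise, the shifts which pass the test \eqref{eq:test} on a given arc form a set of dimension less than one. A perturbation of the field then shows that no wrong shift passes on many arcs at once.

\step{Mating of trees} (Section~\ref{sec:mating}). The main task is to control the lengths of all branches of the two trees simultaneously, so that $Z$ is continuous and encodes these trees (Proposition~\ref{prop:contour}). It then encodes the set of pairs of times at which $\eta$ visits the same point. By a theorem of Borga and Gwynne \cite{BG}, this set determines the decorated surface up to reflection, and the distinction between $L$ and $R$ removes the reflection.

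\section{SLE, LQG and multiplicative chaos}

This section collects the known results that we use. We write $|E|$ for Lebesgue measure. To show that one random object determines another, we will check that two samples of the second, conditionally independent given the first, a.s.\ agree.

\subsection{Basic facts about chordal SLE}\label{sec:sle}

Let $\eta$ be a chordal SLE$_\kappa$ in $\HH$ with $\kappa\in(0,4]$. It is simple and transient, and it meets $\R$ only at $0$. We write $\CR(z)$ for the conformal radius of $\HH\setminus\eta$ seen from $z$.

\begin{enumerate}[(S1)]
\item\label{S1} The Minkowski content $m$ of $\eta$ exists, and $\eta$ can be parametrized so that $m(\eta([s,t]))=t-s$. We always use this parametrization. The mean of $m$ is a constant times $(\im z)^{d-2}\sin^{8/\kappa-1}(\arg z)\,\dd z$ \cite{LR}.

\item\label{S2} For each compact $K\subset\HH$ there is $C$ such that, for $z,w\in K$ and $u,v>0$,
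\[
\PP[\dist(z,\eta)\le u,\ \dist(w,\eta)\le v]\le C(uv)^{2-d}|z-w|^{d-2}
\]
\cite[Theorem 1.1]{RZ}. The $n$-point form of this bound gives $\E[m(B_r(z))^n]\le C_nr^{dn}$ for $z\in K$ and small $r$. By a union bound, a.s.\ for every $s<d$ we have $m(B_r(z))=O(r^s)$ uniformly in $z\in K$.

\item\label{S3} On compact subintervals of $(0,\infty)$, $\eta$ is a.s.\ H\"older continuous with every exponent less than $1/d$ \cite{Zhan,HY}.

\item\label{S4} For $q\in\{L,R\}$, as $u\to0$ the measures $u^{d-2}\mathbf 1\{z\in\HH^q,\ \CR(z)<u\}\,\dd z$ a.s.\ converge vaguely in $\HH$ to $K_\kappa m$. The constant $K_\kappa\in(0,\infty)$ does not depend on $q$ \cite[Theorem 1.1]{PS}.

\item\label{S5} Almost surely, every homeomorphism of $\overline\HH$ which is conformal on $\HH\setminus\eta$ is conformal on $\HH$. See \cite{RS,JS} for $\kappa<4$ and \cite{KMS} for $\kappa=4$.
\end{enumerate}

\subsection{Space-filling SLE and its two trees}\label{sec:sf}

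Let $\eta$ be a whole-plane space-filling SLE$_{\kappa'}$ \cite{IG4}, parametrized for now by Lebesgue measure with $\eta(0)=0$. Let $\tau_z$ be the time at which it hits $z$. The outer boundaries of $\eta((-\infty,\tau_z])$ are the \textbf{left and right flow lines} from $z$ to $\infty$. For fixed $z\ne w$, the left flow lines from $z$ and $w$ a.s.\ merge, and the side on which they merge specifies which of the two points is visited first.

Holden and Sun \cite{HS} constructed the contour functions $Z^0=(L^0,R^0)$ of the two trees of flow lines, with branches measured by $d$-dimensional Minkowski content. Let $\mcl T$ be the real tree coded by $L^0$, that is, the quotient of $\R$ by the pseudometric $L^0_s+L^0_t-2\inf_{[s,t]}L^0$. Let $\pr:\R\to\mcl T$ be the projection and let $\len$ be the length measure on $\mcl T$. The \textbf{ray} from $\pr(t)$ is its ancestral line, which lies in both $\pr((-\infty,t])$ and $\pr([t,\infty))$. Note that $\pr([s,t])$ contains the segment $[\pr(s),\pr(t)]$ and consists of descendants of the lowest point of this segment. The following facts hold, and so do their analogs for $R^0$.

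\begin{enumerate}[(T1)]
\item\label{T1} There is a continuous map $\pi:\mcl T\to\C$ with $\pi\circ\pr=\eta$. For fixed $z$, it a.s.\ maps the ray from $\pr(\tau_z)$ to the left flow line from $z$, and maps $\len$ to Minkowski content. The set $\{(s,t):\eta(s)=\eta(t)\}$ is the smallest closed equivalence relation containing the two relations coded by $L^0$ and $R^0$. See \cite[Theorem 1.3 and Corollary 1.5]{HS}, and also \cite[Section 8]{DMS}.

\item\label{T2} The pair $(\eta,Z^0)$ has stationary increments, and $\eta(\tau_z+\cdot)-z$ has the law of $\eta$ for each $z$. The pair $(\eta(\lambda^2\cdot),Z^0_{\lambda^2\cdot})$ has the law of $(\lambda\eta,\lambda^dZ^0)$ \cite[Theorem 1.3 and Lemma 2.3]{HS}.

\item\label{T3} For each small $\zeta>0$, the $(d/2-\zeta)$-H\"older norm of $Z^0$ on $[0,1]$ has finite moments of all orders \cite[Theorem 1.3]{HS}. So does the $(1/2-\zeta)$-H\"older norm of $\eta$. The latter follows from \cite[Lemma 3.6]{GHM}, (T\ref{T2}) and Kolmogorov's criterion; see also \cite{HY}.
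\end{enumerate}

\subsection{Liouville quantum gravity}

\begin{defn}\label{def:surface}
A \textbf{$\gamma$-LQG surface} is a pair $(U,h)$, with $h$ a distribution on a domain $U$, considered up to the relation $(U,h)\sim(\phi^{-1}(U),h\circ\phi+Q\log|\phi'|)$ for conformal maps $\phi$. Marked points and curves, if present, are transported by $\phi$.
\end{defn}

Let $h^\C$ be a whole-plane GFF with mean zero on the unit circle, and let
\begin{equation}\label{eq:sphere}
h^{\mathrm{sph}}:=h^\C-\gamma\log|\cdot|-\gamma\log|\cdot-1|-(2Q-3\gamma)\log\max(|\cdot|,1).
\end{equation}
The \textbf{unit area quantum sphere} $(\C,h,\infty)$ is obtained by reweighting the law of $h^{\mathrm{sph}}$ by a power of its total area, and then adding the constant which makes this area one \cite{AHS}. We need two theorems about decorated surfaces.

\begin{thm}[{\cite[Theorem 1.8]{She16}, \cite[Proposition 3.3]{Ben}, \cite[Theorem 1.2]{PS}}]\label{thm:zipper}
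Let $\kappa<4$ and $\wt\gamma=\sqrt\kappa$. An independent SLE$_\kappa$ cuts a $(\wt\gamma-2/\wt\gamma)$-quantum wedge into two independent $\wt\gamma$-quantum wedges. The boundary lengths of these two wedges agree along the curve, and equal a constant times the measure \eqref{eq:nu} with $\alpha$ replaced by $\wt\gamma/2$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.7]{BG}}]\label{thm:BG}
In the setting of Theorem~\ref{thm:mating}, the set $\{(s,t)\in[0,1]^2:\eta(s)=\eta(t)\}$ a.s.\ determines $(\C,h,\infty,\eta)$ up to complex conjugation.
\end{thm}

Theorem~\ref{thm:BG} is proved by showing that Tutte embeddings of the adjacency graph of the cells of $\eta$ converge, building on \cite{GMS}.

\subsection{A stationary field and its chaos}\label{sec:chaos}

Let $\Phi$ be the centered Gaussian field on $\C$ with covariance $\mcl K(z-w)$, where
\[
\mcl K(z):=\int_0^1e^{-|z|^2/2t}\,\frac{\dd t}{2t}.
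\]
The range $t>1$ would contribute a smooth field modulo constants, so $h^\C$ is the sum of $\Phi$ and a smooth Gaussian field. Consequently each of our fields can be coupled with $\Phi$, independently of the curve, so that the difference is continuous away from the boundary and the marked points.

Splitting the integral at $t=\lambda^2$ gives $\mcl K=\mcl K_\lambda+\mcl K^\lambda$ and $\Phi=\Phi_\lambda+\Phi^\lambda$, with independent summands. The \textbf{fine field} $\Phi^\lambda$ has the law of $\Phi(\cdot/\lambda)$. The \textbf{coarse field} $\Phi_\lambda$ is smooth, has variance $\log(1/\lambda)$, and its increments have variance at most $|z-w|^2/\lambda^2$. Its oscillation on a ball of radius $\lambda$ therefore has uniformly Gaussian tails. A union bound gives, for $u>0$ and $\rho\ge\lambda$,
\begin{equation}\label{eq:sup}
\PP\Big[\sup_{B_\rho(z)}|\Phi_\lambda|>u\log(1/\lambda)\Big]\le C_u(\rho/\lambda)^2\lambda^{u^2/3}.
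\end{equation}

Let $a>0$, and let $\sigma$ be a measure with locally finite $s$-energy for some $s>a^2$. We use the following standard facts; see \cite{Ber} and \cite[Chapter 3]{BP}. The chaos $M=\lim_{\lambda\to0}\lambda^{a^2/2}e^{a\Phi_\lambda}\sigma$ exists in $L^2$ and has mean $\sigma$. It has no atoms, and it a.s.\ charges any given set which $\sigma$ charges. Its $k$-point density with respect to $\sigma^{\otimes k}$ is $\prod_{i<j}e^{a^2\mcl K(z_i-z_j)}$. Weighting the law by $M(\dd z)$ has the effect of multiplying $M$ by $e^{a^2\mcl K(z-\cdot)}$. If $M^\lambda$ is the chaos of $\Phi^\lambda$, then
\begin{equation}\label{eq:split}
M=\lambda^{a^2/2}e^{a\Phi_\lambda}M^\lambda.
\end{equation}
Finally, if $a=\alpha$, $\sigma=m$ and $h-\Phi$ is continuous, then the limit \eqref{eq:nu} exists in probability and equals a constant times $e^{\alpha(h-\Phi)}M$. In particular, $\nu_{h+f}=e^{\alpha f}\nu_h$ simultaneously for all continuous $f$.

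\section{The two sides determine the curve-decorated surface}\label{sec:weld}

In this section we prove Theorem~\ref{thm:weld}. We first state an intrinsic formula for $\nu$ and deduce the theorem from it. We then prove the formula.

\subsection{An intrinsic formula for the length}

Fix a smooth radial probability density $\theta$ supported in $B_{1/4}(0)$. Let $U\ne\C$ be simply connected and let $h$ be a distribution on $U$. For $z\in U$, let $\varphi_z$ be a conformal map from the unit disk to $U$ with $\varphi_z(0)=z$. Let $\rho_z$ be the pushforward of $\theta$ under $\varphi_z$, and set
\[
X(z):=(h\circ\varphi_z+Q\log|\varphi_z'|,\theta)=(h,\rho_z)+Q\log\CR(z,U).
\]
For small $\delta>0$, let $\beta=\beta_\delta$ be the smaller root of $\beta Q-\beta^2/2=d+\delta$, so that $\beta\downarrow\alpha$ as $\delta\downarrow0$. Define
\begin{equation}\label{eq:Theta}
\Theta_\delta(\dd z):=\delta\,e^{\beta X(z)}\,\CR(z,U)^{-2}\,\dd z.
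\end{equation}
The function $X$ and the hyperbolic area $\CR(z,U)^{-2}\dd z$ are both preserved by the coordinate changes of Definition~\ref{def:surface}. Hence $\Theta_\delta$ depends only on the LQG surface. We write $\Theta^q_\delta$ for the measure associated with $(\HH^q,h)$.

\begin{prop}\label{prop:residue}
There is a constant $c_*=c_*(\gamma,\kappa,\theta)\in(0,\infty)$ such that, for each $q\in\{L,R\}$, we have $\Theta^q_\delta\to c_*\nu$ in probability as $\delta\to0$, for the vague topology on $\HH$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:weld} assuming Proposition~\ref{prop:residue}]
By (S\ref{S2}) and Section~\ref{sec:chaos}, the measure $\nu$ is locally finite in $\HH$, has no atoms and charges every arc of $\eta$. For Assertion 1 it remains to look near $0$. A variance computation gives
\[
\E[\nu_{h^\circ}(\dd z)\mid\eta]=\big(|z|^2/(2\im z)\big)^{\alpha^2/2}m(\dd z).
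\]
By (S\ref{S1}), the expected $\nu_{h^\circ}$-mass of $\{2^{-n-1}\le|z|\le2^{-n}\}$ equals $C2^{-n(d+\alpha^2/2)}=C2^{-n\alpha Q}$. The constant is finite because the total power of $\sin(\arg z)$ is $\kappa/8+8/\kappa-2-\alpha^2/2\ge0$. So $|z|^{-\alpha a}$ is a.s.\ $\nu_{h^\circ}$-integrable near $0$ for all $a<Q$, and \eqref{eq:adm} gives Assertion 1.

Choose $\delta_n\to0$ along which the convergence in Proposition~\ref{prop:residue} is almost sure for both values of $q$. The map $\phi^L$ extends to a homeomorphism of the closures which sends $\eta$ to $[0,\infty)$. If $f\in C_c(\HH\cup(0,\infty))$, then $f\circ\phi^L$ extends to a function in $C_c(\HH)$. Therefore the measures \eqref{eq:Theta}, computed in the embedding of $\mcl W^L$ given by $\phi^L$, converge along $(\delta_n)$ to $c_*\phi^L_*\nu$, vaguely on $\HH\cup(0,\infty)$. The same holds on the right side. This proves Assertion 2.

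Now let $(h_1,\eta_1)$ and $(h_2,\eta_2)$ be conditionally independent given $(\mcl W^L,\mcl W^R)$. There are conformal maps $\psi^q:\HH^q_1\to\HH_2^q$ which identify the fields and the marked points. By Assertions 1 and 2, both maps send each point of $\eta_1$ to the unique point of $\eta_2$ at the same quantum length from $0$. They thus combine to a homeomorphism $\psi$ of $\overline\HH$. By (S\ref{S5}), $\psi$ is conformal, and so it is a dilation. The same argument shows that the welding is unique.

It remains to see that $T:=h_1-h_2\circ\psi-Q\log|\psi'|$ vanishes. This distribution is supported on $\eta_1$ and belongs to $H^{-\ep}_{\mathrm{loc}}$ for every $\ep>0$. Let $\chi_r$ be a smooth cutoff equal to one near $\eta_1$, supported in its $r$-neighborhood, with gradient $O(1/r)$. Within a compact set this neighborhood has area $O(r^{2-d})$. Interpolating between $L^2$ and $H^1$ gives $\|\chi_rf\|_{H^\ep}=O(r^{(2-d)/2-\ep})$ for each test function $f$. Hence $(T,f)=(T,\chi_rf)\to0$.
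\end{proof}

\subsection{Proof of Proposition~\ref{prop:residue}}

\begin{proof}[Proof of Proposition~\ref{prop:residue}]
Fix $q$ and a compact set $K\subset\HH$.

\step{Step 1: The reference measures.} Let $\sigma_\delta(\dd z):=\delta\CR(z)^{d-2+\delta}\mathbf 1_{\HH^q}(z)\,\dd z$. We have
\[
\sigma_\delta(\dd z)=(2-d-\delta)\int_0^\infty\delta u^{\delta-1}\big[u^{d-2}\mathbf 1\{z\in\HH^q,\ \CR(z)<u\}\,\dd z\big]\,\dd u.
\]
For each $u_0>0$, the range $u>u_0$ contributes $O(\delta)\,\dd z$. So (S\ref{S4}) shows, as in \cite{PS}, that a.s.\ $\sigma_\delta\to\sigma_0:=(2-d)K_\kappa m$ vaguely. If $z\in K$ and $u$ is small, then $\CR(z)<u$ implies $\dist(z,\eta)<u$. Thus (S\ref{S2}) gives
\begin{equation}\label{eq:two}
\E[\sigma_\delta(\dd z)\sigma_{\delta'}(\dd w)]\le C|z-w|^{d-2}\,\dd z\,\dd w\qquad\text{on }K\times K,
\end{equation}
uniformly over small $\delta,\delta'>0$. By Fatou's lemma we may also take $\delta$ or $\delta'$ to be $0$.

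\step{Step 2: The zero-boundary GFF.} Suppose first that $h$ is a zero-boundary GFF on $\HH$, with covariance $G(z,w)=\log|z-\bar w|-\log|z-w|$. We condition on $\eta$ and put $Y(z):=(h,\rho_z)$. The functions
\[
\log\big|\varphi_z(u)-\overline{\varphi_z(v)}\big|\qquad\text{and}\qquad\log\left|\frac{\varphi_z(u)-\varphi_z(v)}{u-v}\right|
\]
are harmonic in each of $u$ and $v$. Since $\theta$ is radial, we get
\[
\operatorname{Var}Y(z)=-\log\CR(z)+\log(2\im z)+c_\theta,\qquad c_\theta:=-\iint\log|u-v|\,\theta(u)\theta(v)\,\dd u\,\dd v.
\]
Set $w_\beta(z):=(2e^{c_\theta}\im z)^{\beta^2/2}$. By our choice of $\beta$,
\[
\Theta^q_\delta(\dd z)=w_\beta(z)\,e^{\beta Y(z)-\frac{\beta^2}2\operatorname{Var}Y(z)}\,\sigma_\delta(\dd z).
\]
With $c_*:=(2-d)K_\kappa e^{\alpha^2c_\theta/2}$, the measure $c_*\nu$ is $w_\alpha$ times the mean-normalized $\alpha$-chaos of $h$ over $\sigma_0$. Hence, for $f$ continuous and supported in $K$,
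\begin{equation}\label{eq:L2}
\E\Big[\Big(\int f\,\dd\Theta^q_\delta-c_*\int f\,\dd\nu\Big)^2\,\Big|\,\eta\Big]=I_{\delta,\delta}-2I_{\delta,0}+I_{0,0},
\end{equation}
where, with $\beta_0=\alpha$,
\[
I_{\delta,\delta'}:=\iint(fw_{\beta_\delta})(z)\,(fw_{\beta_{\delta'}})(w)\,e^{\beta_\delta\beta_{\delta'}\overline G(z,w)}\,\sigma_\delta(\dd z)\,\sigma_{\delta'}(\dd w).
\]
Here $\overline G(z,w)$ is the average of $G$ against $\rho_z\otimes\rho_w$, and $\rho_z$ is interpreted as the point mass at $z$ when $z\in\eta$.

By superharmonicity of $G$ in each variable, $\overline G\le G$. By \eqref{eq:two}, the contribution of $\{|z-w|<r\}$ to each of the three integrals has expected absolute value at most $Cr^{d-\beta^2}$. Since $\alpha^2<d$, this tends to zero as $r\to0$, uniformly in small $\delta$.

By Koebe distortion, $\varphi_z(B_{1/4}(0))\subset B_{\CR(z)/2}(z)$. By harmonicity, $\overline G(z,w)=G(z,w)$ whenever $|z-w|>(\CR(z)+\CR(w))/2$, where we set $\CR=0$ on $\eta$. Moreover, $\sigma_\delta(K\cap\{\CR\ge u\})\to0$ for each $u>0$. So, after inserting a continuous cutoff which vanishes near the diagonal, Step 1 shows that the three integrals a.s.\ have the same limit. It follows that \eqref{eq:L2} tends to zero in probability.

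\step{Step 3: Adding a continuous function.} An admissible field is a zero-boundary GFF plus a random continuous function $g'$. Adding $g'$ multiplies $\Theta^q_\delta$ by $e^{\beta(g',\rho_z)}$ and multiplies $\nu$ by $e^{\alpha g'}$. On $K\cap\{\CR<u\}$, these two factors are uniformly close when $u$ and $\delta$ are small. On $K\cap\HH^q\cap\{\CR\ge u\}$, the function $X$ is bounded for both fields, so both measures have mass $O(\delta)$. The convergence therefore persists.
\end{proof}

\section{Interplay between the harmonic measures on the two sides}\label{sec:rigid}

Throughout this section $\kappa<4$. Our goal is Theorem~\ref{thm:rigid}. Sections~\ref{sec:exp} and~\ref{sec:exp2} compute two exponents of $F^R$, and Section~\ref{sec:shift} excludes the wrong shifts.

\subsection{Preliminary lemmas about exponents}\label{sec:exp}

\begin{defn}
Let $F$ be continuous and strictly increasing on an open interval, and let $\mu$ be a locally finite measure on this interval. We say that $F$ has \textbf{$\mu$-typical exponent $a>0$} if, for every compact subinterval $J$ and every $\ep>0$, there is $c>0$ such that
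\begin{equation}\label{eq:typ}
\mu\big\{t\in J:F(t+r)-F(t)\notin[r^{a+\ep},r^{a-\ep}]\big\}\le r^c\qquad\text{for all small $r$}.
\end{equation}
\end{defn}

The following rules are immediate from monotonicity. It is enough to check \eqref{eq:typ} for dyadic $r$. If $F$ has $\mu$-typical exponent $a$, then $F^{-1}$ has $F_*\mu$-typical exponent $1/a$. If also $G$ has $F_*\mu$-typical exponent $a'$, then $G\circ F$ has $\mu$-typical exponent $aa'$. Exponents at a point invert and multiply in the same way. Neither notion changes if $\dd F$ or $\mu$ is multiplied by a positive continuous function. By the Borel--Cantelli lemma, a $\mu$-typical exponent is the exponent at $\mu$-a.e.\ point.

In the next lemma we fix a realization of $\eta$ satisfying (S\ref{S2}) and (S\ref{S3}). For $a\in(0,1]$ and $E\subset(0,\infty)$, we write $M(E)$ for the mass of $\eta(E)$ under the $a$-chaos of $\Phi$ over $m$. Thus $\E M(E)=|E|$. Exponents of $M$ refer to its distribution function.

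\begin{lem}\label{lem:chaos}
Let $J\subset(0,\infty)$ be a compact interval.
\begin{enumerate}
\item For each fixed $t>0$, a.s.\ $M$ has exponent $(d+a^2/2)/d$ at $t$.
\item Almost surely, $M$ has $M$-typical exponent $(d-a^2/2)/d$.
\item Let $E_n\subset J$ be deterministic Borel sets and let $c>0$. If, with positive probability, $M(E_n)\le2^{-cn}$ for all large $n$, then $|E_n|\le2^{-cn/6}$ for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants may depend on $\eta$ and $J$. Let $s\in(1,d)$, so that $s>a^2$. The function $e^{a^2\mcl K(z)}-1$ is $O(|z|^{-a^2})$ near $0$ and has Gaussian decay at infinity. Summing over dyadic annuli and using (S\ref{S2}), we get
\begin{equation}\label{eq:kernel}
\int_J\big(e^{a^2\mcl K^\lambda(\eta(t)-\eta(t'))}-1\big)\,\dd t'\le C\lambda^s,\qquad t\in J.
\end{equation}
So $\operatorname{Var}M^\lambda(E)\le C\lambda^s|E|$ for $E\subset J$, and Chebyshev's inequality gives
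\begin{equation}\label{eq:cheb}
\PP\big[M^\lambda(E)\notin[|E|/2,2|E|]\big]\le C\lambda^s/|E|.
\end{equation}

\step{Assertion 3.} Suppose that $|E_n|>\lambda:=2^{-cn/6}$ along a subsequence. By \eqref{eq:cheb} and \eqref{eq:sup}, with probability tending to one, $M^\lambda(E_n)\ge\lambda/2$ and $|\Phi_\lambda|\le3\log(1/\lambda)$ on $\eta(J)$. Then \eqref{eq:split} gives $M(E_n)\ge\lambda^5>2^{-cn}$. This contradicts the hypothesis.

\step{Assertion 1.} Given a small $\ep>0$, let $u=\ep/4$ and $\zeta=u^2/100$, and set
\[
\lambda:=r^{1/d+\zeta},\qquad\rho:=r^{1/d-\zeta}.
\]
By (S\ref{S3}), $\eta([t,t+r])\subset B_\rho(\eta(t))$ for all $t\in J$ once $r$ is small. Choose $s$ so close to $d$ that $\lambda^s\le r^{1+\zeta}$. We apply \eqref{eq:sup}, and \eqref{eq:cheb} on a slightly larger interval. Outside an event of probability $O(r^\zeta)$, uniformly in $t\in J$,
\begin{equation}\label{eq:good}
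M^\lambda([t,t+r])\in[r/2,2r]\qquad\text{and}\qquad|\Phi_\lambda|\le u\log(1/\lambda)\ \text{ on }\eta([t,t+r]).
\end{equation}
On \eqref{eq:good}, formula \eqref{eq:split} shows that $M([t,t+r])$ is within a factor $r^{\pm\ep/2}$ of $r^{(d+a^2/2)/d}$. We conclude by the Borel--Cantelli lemma along dyadic $r$.

\step{Assertion 2.} Weighting the law by $M(\dd t)$ multiplies $M$ by $e^{a^2\mcl K_\lambda}e^{a^2\mcl K^\lambda}$, both kernels being evaluated at $\eta(t)-\eta(\cdot)$. On $[t,t+r]$ we have
\[
\log(1/\rho)-1\le\mcl K_\lambda\le\log(1/\lambda),
\]
so the first factor is $r^{-a^2/d+O(\zeta)}$. The second factor is at least one. By \eqref{eq:kernel}, its integral over $[t,t+r]$ against $M^\lambda$ has mean at most $2r$ for small $r$, so it exceeds $r^{1-\zeta}$ with probability at most $2r^\zeta$. Together with \eqref{eq:good}, this shows that under the weighted law $M([t,t+r])$ is within a factor $r^{\pm\ep}$ of $r^{(d-a^2/2)/d}$, except with probability $O(r^\zeta)$. Integrating over $t\in J$, the left side of \eqref{eq:typ} has mean $O(r^\zeta)$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
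\end{proof}

We also need the corresponding statement for ordinary boundary length. Set $v:=4/(4-\kappa)$.

\begin{lem}\label{lem:wedge}
Let $\wt\gamma=\sqrt\kappa$, and embed a $\wt\gamma$-quantum wedge in $(\HH,0,\infty)$. Let $B(y)$ be the boundary length of $[0,y]$. Almost surely, $B^{-1}$ has Lebesgue-typical exponent $v$. For each fixed $x>0$, a.s.\ $B^{-1}$ has exponent $v$ at $x$.
\end{lem}

\begin{proof}
For the first claim, we show that $B$ has $\dd B$-typical exponent $b:=1-\kappa/4$. This property is unaffected by dilations and by adding a continuous function to the field. So we may replace $\dd B$ by the boundary measure $\mu$ of a free-boundary GFF. For intervals $I$ in a fixed compact set and $p\in(0,4/\kappa)$, we have \cite[Chapter 3]{BP}
\[
\E\mu(I)^p\le C|I|^{\xi(p)},\qquad\xi(p)=(1+\kappa/4)p-\kappa p^2/4.
\]
Note that $\xi(1)=1$ and $\xi'(1)=b$. Let $3I$ denote the concentric interval of triple length. Summing over the dyadic intervals $I$ of length $r$ in the compact set, for small $p>0$,
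\begin{align*}
\E\sum_I\mu(I)\mathbf 1\{\mu(I)<r^{b+\ep}\}&\le Cr^{p(b+\ep)+\xi(1-p)-1}=Cr^{p\ep-\kappa p^2/4},\\
\E\sum_I\mu(I)\mathbf 1\{\mu(3I)>r^{b-\ep}\}&\le Cr^{-p(b-\ep)+\xi(1+p)-1}=Cr^{p\ep-\kappa p^2/4}.
\end{align*}
For $y\in I$ we have $\mu(I\cap[y,\infty))\le\mu([y,y+r])\le\mu(3I)$. The set of $y\in I$ with $\mu(I\cap[y,\infty))<r^\ep\mu(I)$ has mass at most $r^\ep\mu(I)$. Taking $p$ small and using Markov's inequality and the Borel--Cantelli lemma, we get \eqref{eq:typ} with $2\ep$ in place of $\ep$.

It follows that the second claim holds for Lebesgue-a.e.\ $x$. The law of the wedge is invariant under multiplying all lengths by a constant \cite[Proposition 1.7]{She16}, so the claim holds for every $x>0$.
\end{proof}

\subsection{The exponents at length-typical and at left-harmonic points}\label{sec:exp2}

\begin{prop}\label{prop:exponents}
Let $A_0:=v/(d-\alpha^2/2)$. Almost surely:
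\begin{enumerate}
\item $F^R$ has Lebesgue-typical exponent $A_0$;
\item $F^R$ has exponent $A$ at $\dd F^L$-a.e.\ point.
\end{enumerate}
Moreover, $A=A_0$ if and only if $\kappa=\gamma^2$.
\end{prop}

\begin{proof}
Normalize $\phi^q$ by $\Omega^q(1)=1$, so that $\Omega^q$ is a function of $\eta$. Let $\wt h$ be the field of Theorem~\ref{thm:zipper}, sampled independently of $(h,\eta)$. Define $\wt N$ and $\wt F^q$ as in \eqref{eq:F}, with the matched length of $\wt h$ in place of $\nu$. By Theorem~\ref{thm:zipper}, the functions $\wt F^L$ and $\wt F^R$, viewed modulo constant factors, are independent, and Lemma~\ref{lem:wedge} applies to each of them. Lemma~\ref{lem:chaos} applies to $\dd N$ with $a=\alpha$, and to $\dd\wt N$ with $a=\sqrt\kappa/2$. In the latter case $d-a^2/2=1$ and $d+a^2/2=1+\kappa/4$.

\step{Length-typical points.} The function $\wt N$ has $\dd\wt N$-typical exponent $1/d$, and $\wt F^R$ has Lebesgue-typical exponent $v$. Hence $\Omega^R=\wt F^R\circ\wt N$ has $\dd\wt N$-typical exponent $v/d$.

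The exceptional sets in \eqref{eq:typ} for $\Omega^R$ depend only on $\eta$. Given $\eta$, some deterministic value of $c$ works with positive probability. So Assertion 3 of Lemma~\ref{lem:chaos} shows that $\Omega^R$ has Lebesgue-typical exponent $v/d$. Since $\E M(E)=|E|$, Markov's inequality and the Borel--Cantelli lemma show that $\Omega^R$ also has $\dd N$-typical exponent $v/d$. Finally, $N$ has $\dd N$-typical exponent $(d-\alpha^2/2)/d$. Assertion 1 follows, since $F^R=\Omega^R\circ N^{-1}$.

\step{Left-harmonic points.} By independence and the second claim of Lemma~\ref{lem:wedge}, $\wt F^R$ has exponent $v$ at $\dd\wt F^L$-a.e.\ point. In other words, it has exponent $v$ at $\wt N(t)$ for $\dd\Omega^L$-a.e.\ $t$. The measure $\dd\Omega^L$ depends only on $\eta$. So Assertion 1 of Lemma~\ref{lem:chaos} and Fubini's theorem show that, at $\dd\Omega^L$-a.e.\ $t$, the exponents of $\wt N$ and $N$ are $(1+\kappa/4)/d$ and $(d+\alpha^2/2)/d=\alpha Q/d$. At such a $t$, the function $\Omega^R$ has exponent $v(1+\kappa/4)/d$. Hence $F^R$ has exponent $v(1+\kappa/4)/(\alpha Q)=A$ at $N(t)$.

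\medskip

To compare the two values, write
\[
\frac A{A_0}=\frac{d+\kappa/8}{d-\kappa/8}\cdot\frac{d-\alpha^2/2}{d+\alpha^2/2}.
\]
This equals one if and only if $\alpha=\sqrt\kappa/2$. Since $Q=d/\alpha+\alpha/2$, that is equivalent to $\gamma=\sqrt\kappa$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:rigid} and Corollary~\ref{cor:sing}}\label{sec:shift}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Assertion 2 of Proposition~\ref{prop:exponents} shows that $s=0$ passes the test \eqref{eq:test}. We must rule out all other shifts. Let $\mcl X$ be the set of points at which $F^R$ has exponent $A$. We write $E^{(r)}$ for the $r$-neighborhood of a set $E$.

\step{Step 1: The set $\mcl X$ is small.} Let $J=[u,u']\subset(0,\infty)$ and $\ep=|A-A_0|/4$. Let $\mcl X_j$ be the set of $x\in N(J)$ such that
\[
r^{A+\ep}\le F^R(x+r)-F^R(x)\le r^{A-\ep}\qquad\text{for all }r\le1/j.
\]
These sets increase with $j$ and cover $\mcl X\cap N(J)$. Let $x\in\mcl X_j$ and let $r$ be small, depending on $j$. If $A<A_0$, then for every $y\in[x-r/2,x]$,
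\[
F^R(y+r)-F^R(y)\ge(r/2)^{A+\ep}>r^{A_0-\ep}.
\]
If $A>A_0$, then for every $y\in[x,x+r/2]$,
\[
F^R(y+r)-F^R(y)\le(2r)^{A-\ep}<r^{A_0+\ep}.
\]
In both cases $x$ is an endpoint of an interval of length $r/2$ which is exceptional for the exponent $A_0$. Assertion 1 of Proposition~\ref{prop:exponents} then bounds the size of any $r$-separated subset of $\mcl X_j$. We obtain $c\in(0,1)$, depending on $J$ and the realization but not on $j$, such that $|\mcl X_j^{(r)}|=O(r^c)$ as $r\to0$.

\step{Step 2: Few shifts work for a given arc.} For a compact time interval $I'=[p,p']\subset(0,\infty)$, let $S(I')$ be the set of $y\in\R$ such that
\[
N(u)+y+N(t)-N(p)\in\mcl X\cap(N(u),N(u'))\qquad\text{for $\dd\Omega^L$-a.e.\ }t\in I'.
\]
This set depends only on $\eta$ and on the restrictions of $\nu$ to $\eta(I')$ and $\eta(J)$. Let $\omega$ be the law of $N(u)+N(t)-N(p)$, where $t$ is sampled from $\dd\Omega^L|_{I'}$ normalized to have mass one. Each $y\in S(I')$ belongs to one of the bounded sets
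\[
S_j:=\{y:\omega(\mcl X_j-y)\ge1/2\}.
\]
If $y\in S_j^{(r)}$, then $\omega(\mcl X_j^{(r)}-y)\ge1/2$. Integrating over $y$ gives $|S_j^{(r)}|\le2|\mcl X_j^{(r)}|=O(r^c)$. Thus $S(I')$ is a countable union of sets of upper box dimension at most $1-c$.

\step{Step 3: A wrong shift forces a coincidence.} Suppose that $s\ne0$ passes the test on $I$. After shrinking $I$, we can choose $J$ with rational endpoints so that $N(J)$ is disjoint from $I$ and contains $I+s$ in its interior. Let $c$ be as in Step 1 and choose an integer $k>1/c$. Choose disjoint intervals $I_i=[p_i,p_i']\subset N^{-1}(I)$, for $1\le i\le k$, with rational endpoints and in increasing order. Then $N(p_i)+s-N(u)\in S(I_i)$ for every $i$. Hence
\[
\mathbf o:=\big(N(p_i)-N(p_1)\big)_{i=2}^k\quad\text{belongs to}\quad\mcl S:=\big\{(y_i-y_1)_{i=2}^k:y_i\in S(I_i)\text{ for all }i\big\}.
\]
By Step 2, the set $\mcl S\subset\R^{k-1}$ has Hausdorff dimension at most $k(1-c)<k-1$, so it is Lebesgue-null. There are countably many choices of $k$, $J$ and $I_1,\dots,I_k$ with $J\cap[p_1,p_k']=\emptyset$. It therefore suffices to show that, for each fixed choice, the event
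\[
\mcl E:=\{\mcl S\text{ is Lebesgue-null and }\mathbf o\in\mcl S\}
\]
has probability zero.

\step{Step 4: Perturbing the gaps.} Condition on $\eta$ and $g$. For $1\le i<k$, take a smooth non-negative bump function centered at a point of $\eta((p_i',p_{i+1}))$, with support so small that it meets $\eta$ only in this arc. Subtract from it a copy rotated about $0$, placed so that its support lies in $\HH\setminus\eta$. This is possible for small bumps, because $\eta$ stays away from $\R$ in every compact annulus around $0$. The resulting function $f_i$ has mean zero on every semicircle centered at $0$. By the Cameron--Martin theorem, for each $\mathbf x\in\R^{k-1}$ the law of $h+\sum_ix_if_i$ is equivalent to the law of $h$.

This perturbation does not change $\nu$ on $\eta(J)$ or on any $\eta(I_i)$, so it does not change $\mcl S$. It replaces the length of the $i$th gap by
\[
\int_{\eta((p_i',p_{i+1}))}e^{\alpha x_if_i}\,\dd\nu,
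\]
which is a smooth function of $x_i$ with positive derivative. So $\mathbf x\mapsto\mathbf o$ is a diffeomorphism onto its image, and $\mcl E$ holds for the perturbed field only for a null set of $\mathbf x$. By Fubini's theorem, there is a deterministic $\mathbf x$ for which it has conditional probability zero. Equivalence of the laws gives $\PP[\mcl E]=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
Fix $x>0$ and rational times $0<u<u'$. The set $(\mcl X\cap(N(u),N(u')))-N(u)$ is a.s.\ Lebesgue-null, and it depends only on $\eta$ and on the restriction of $\nu$ to $\eta([u,u'])$. Perturbing the field along $\eta((0,u))$ as in Step 4 shows that a.s.\ this set does not contain $x-N(u)$. Thus $\PP[x\in\mcl X]=0$. Under the product of the marginals, $\dd F^L$ therefore a.s.\ gives no mass to $\mcl X$. Under the joint law it is carried by $\mcl X$, by Proposition~\ref{prop:exponents}.
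\end{proof}

\section{The boundary length process determines the space-filling SLE and the LQG}\label{sec:mating}

We now prove Theorem~\ref{thm:mating}. Here $\gamma<2$ and $\kappa=16/\kappa'<4$, so $\alpha<1$. We use the notation of Section~\ref{sec:sf}.

The tree $\mcl T$ carries chaos measures with reference measure $\len$. We write $M$ for the $\alpha$-chaos of $\Phi\circ\pi$, and $\nu_h$ for the measure defined by \eqref{eq:nu} with $h_\ep\circ\pi$ and $\len$ in place of $h_\ep$ and $m$. The measure $\len$ is carried by the countably many segments $[\pr(s),\pr(t)]$ with $s,t$ dyadic. Lemma~\ref{lem:frost} below provides the energy bound on these segments, so the facts of Section~\ref{sec:chaos} apply. In particular, these measures have no atoms and charge every non-trivial segment. We define
\begin{equation}\label{eq:L}
L_t:=\nu_h(\text{the ray from }\pr(t)),
\end{equation}
and we define $R$ in the same way from the other tree. By (T\ref{T1}), $L_{\tau_z}$ is the quantum length of the left flow line from $z$. Since $d+\alpha^2/2=\alpha Q$, any given affine change of coordinates a.s.\ preserves these lengths. So $Z$ does not depend on the embedding.

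\subsection{Proof of Theorem~\ref{thm:mating}, assuming continuity}

\begin{prop}\label{prop:contour}
Let $h$ be the field of the unit area quantum sphere, and let $\eta$ be parametrized by Lebesgue measure. Almost surely, $L$ is finite and continuous on $\R$, and $L_t\to0$ as $t\to\pm\infty$. The same holds for $R$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:mating} assuming Proposition~\ref{prop:contour}]
The time change from Lebesgue measure to LQG area is a homeomorphism from $\R$ to $(0,1)$, and rays have positive length. This gives Assertion 1. From now on we use the LQG area parametrization.

The set $\pr([s,t])$ contains the lowest point of $[\pr(s),\pr(t)]$ and consists of descendants of this point. Therefore
\[
L_s+L_t-2\inf_{[s,t]}L=\nu_h([\pr(s),\pr(t)]).
\]
The right side vanishes exactly when $\pr(s)=\pr(t)$. So $L$ codes the same equivalence relation as the time-changed $L^0$, and likewise for $R$. By (T\ref{T1}), $Z$ determines $\{(s,t):\eta(s)=\eta(t)\}$.

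Let $(h_1,\eta_1)$ and $(h_2,\eta_2)$ be conditionally independent given $Z$. By Theorem~\ref{thm:BG}, they are related by a coordinate change $f$ with $f\circ\eta_1=\eta_2$, where $f$ is affine or conjugate affine. The LQG area measure is independent of the unparametrized curve. So, for a.e.\ $t$, the left flow line from $\eta_i(t)$ is the curve
\[
\ell\mapsto\eta_i\big(\inf\{u\ge t:L_u=L_t-\ell\}\big),\qquad0\le\ell<L_t.
\]
Thus $f$ maps these left flow lines of $\eta_1$ to the corresponding ones of $\eta_2$. For a.e.\ $s<t$, the flow line from $\eta_i(s)$ merges into the flow line from $\eta_i(t)$ on a side which does not depend on $i$. An orientation-reversing map would exchange the sides. Hence $f$ is affine, which proves Assertion 2.
\end{proof}

\subsection{Uniform control of the branches}

\begin{lem}\label{lem:frost}
Let $\sigma=[\pr(0),\pr(1)]$ and $s<d$. There is a random variable $H$ with finite moments of all orders such that $\len(\sigma)\le H$ and
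\[
\len(\sigma\cap\pi^{-1}(B_r(z)))\le Hr^s\qquad\text{for all }z\in\C\text{ and }r\in(0,1].
\]
\end{lem}

\begin{proof}
Fix a small $\zeta>0$ and divide $[0,1]$ into $\lceil r^{-2}\rceil$ equal intervals. By (T\ref{T3}), there is $H_1\ge1$, with finite moments of all orders and not depending on $r$, such that each of these intervals $J$ satisfies
\[
\operatorname{diam}\pr(J)\le H_1r^{d-\zeta}\qquad\text{and}\qquad\operatorname{diam}\eta(J)\le H_1r^{1-\zeta}.
\]
The sets $\eta(J)$ have area at least $r^2/2$ and overlap in null sets. So at most $CH_1^2r^{-2\zeta}$ of them meet $B_r(z)$. The sets $\pr(J)$ cover $\sigma$, and each meets $\sigma$ in a set of length at most $H_1r^{d-\zeta}$. This gives the bound $CH_1^3r^{d-3\zeta}$. The case $r=1$ also gives $\len(\sigma)\le H_1$.
\end{proof}

Let $D(s,t):=M([\pr(s),\pr(t)])$. For a time interval $J$, let $\Delta(J):=\sup_{s,t\in J}D(s,t)$.

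\begin{lem}\label{lem:chain}
Almost surely, $D(s,t)\to0$ as $|s-t|\to0$, uniformly on compact sets. Moreover, $\E[\Delta([0,1])^p]<\infty$ for some $p>1$.
\end{lem}

\begin{proof}
The function $x\mapsto xQ-x^2/2$ increases on $[0,Q]$, and it exceeds $2$ exactly on $(\gamma,4/\gamma)$. In particular $\alpha<\gamma$. We also have
\[
\frac{2d}{\alpha^2}-\frac\gamma\alpha=\frac{4/\gamma-\alpha}\alpha>1,
\]
so there is an integer $k$ with $\gamma/\alpha<k<2d/\alpha^2$. Choose $p$ with $\gamma/\alpha<p<\min\{k,4/(\gamma\alpha)\}$. Then $p>1$ and $\xi:=\alpha pQ-(\alpha p)^2/2>2$.

For a symmetric array of positive numbers, the inequality of arithmetic and geometric means gives $\prod_{i<j}a_{ij}\le\frac1k\sum_i\prod_{j\ne i}a_{ij}^{k/2}$. Since $k\alpha^2/2<d$, Lemma~\ref{lem:frost} yields
\[
\E[D(0,1)^k\mid\eta]\le\int_\sigma\Big(\int_\sigma e^{k\alpha^2\mcl K(\pi(x)-\pi(y))/2}\len(\dd y)\Big)^{k-1}\len(\dd x)\le CH^k.
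\]
Thus $\E[D(0,1)^p]<\infty$.

Let $\lambda\le1$ and $\sigma_\lambda:=[\pr(0),\pr(\lambda^2)]$. By (T\ref{T2}), $M^\lambda(\sigma_\lambda)$ has the law of $\lambda^dD(0,1)$. We use \eqref{eq:split}, condition on $\eta$ and $M^\lambda$, and apply Minkowski's integral inequality to the coarse field. This gives
\[
\E[D(0,\lambda^2)^p]\le\lambda^{-\alpha^2p(p-1)/2}\,\E[M^\lambda(\sigma_\lambda)^p]=C\lambda^\xi.
\]
By stationarity, $\E[D(s,t)^p]\le C|t-s|^{\xi/2}$ for $|t-s|\le1$. The function $D$ satisfies the triangle inequality and $\xi/2>1$. So Kolmogorov's chaining argument proves both claims for dyadic times.

For general $s$ and $t$, every compact part of the open segment between $\pr(s)$ and $\pr(t)$ lies in $[\pr(s'),\pr(t')]$ once $s'$ and $t'$ are close to $s$ and $t$. As $M$ has no atoms, $D(s,t)\le\liminf D(s',t')$ along dyadic approximations. Hence both claims extend to all times.
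\end{proof}

\subsection{Proof of Proposition~\ref{prop:contour}}

\begin{proof}[Proof of Proposition~\ref{prop:contour}]
By absolute continuity, and since additive constants play no role, we may take $h=h^{\mathrm{sph}}$. For a measure $\mu$ on $\mcl T$ and $U\subset\C$, let $\Lambda_\mu(U)$ be the supremum over all rays of the $\mu$-mass of the part of the ray in $\pi^{-1}(U)$.

\step{Step 1: A first moment bound.} If $J$ is a compact interval, a ray meets $\pr(J)$ in a possibly empty segment with endpoints in $\pr(J)$. This segment has $M$-mass at most $\Delta(J)$. Let $U$ be the closed disk of radius $2$ about $0$. We partition $\R$ into unit intervals and average over the offset of the partition, obtaining
\[
\Lambda_M(U)\le\int_\R\mathbf 1\{\eta([t,t+1])\cap U\ne\emptyset\}\,\Delta([t,t+1])\,\dd t.
\]
Substitute $t=\tau_z$, which turns $\dd t$ into Lebesgue measure on $\C$. By translation invariance of $\Phi$ and (T\ref{T2}),
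\[
\E\Lambda_M(U)\le\E\Big[\Delta([0,1])\cdot\big|\{z:(z+\eta([0,1]))\cap U\ne\emptyset\}\big|\Big].
\]
The area on the right is at most a constant times $(2+\operatorname{diam}\eta([0,1]))^2$. So the expectation is finite, by Lemma~\ref{lem:chain}, (T\ref{T3}) and H\"older's inequality. By translation, $\Lambda_M$ is a.s.\ finite on every bounded set.

\step{Step 2: The marked points.} Let $\mathbb A:=\{1\le|z|\le2\}$ and $Y:=\Lambda_{\nu_{h^\C}}(\mathbb A)$. Since $h^\C-\Phi$ is a smooth Gaussian field, Step 1 gives $\E\log^+Y<\infty$. For $z_0\in\{0,1\}$ and $n\in\mathbb Z$, translation and scale invariance of the field and the curve give
\[
\Lambda_{\nu_{h^\C}}(z_0+2^n\mathbb A)=2^{n\alpha Q}\,e^{\alpha h^\C_{2^n}(z_0)}\,Y_{z_0,n},
\]
where each $Y_{z_0,n}$ has the law of $Y$. Almost surely, both $\log^+Y_{z_0,n}$ and $h^\C_{2^n}(z_0)$ are $o(|n|)$ as $|n|\to\infty$. Inserting the logarithmic terms of \eqref{eq:sphere}, we get
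\[
\Lambda_{\nu_h}(z_0+2^n\mathbb A)\le2^{-|n|\alpha(Q-\gamma)+o(|n|)}\qquad\text{as }n\to\pm\infty.
\]
This is summable, because $Q>\gamma$. The set $\pi^{-1}(\{0,1\})$ has zero length by Lemma~\ref{lem:frost}. Hence $\Lambda_{\nu_h}(U)\to0$ as $U$ shrinks to any of $0$, $1$ and $\infty$. Away from these points, $\nu_h$ has a locally bounded density with respect to $M$. So $\Lambda_{\nu_h}(\C)<\infty$, and $L$ is finite.

\step{Step 3: Continuity.} We have $|L_t-L_s|\le\nu_h([\pr(s),\pr(t)])$, and $\pi$ maps this segment into $\eta([s,t])$. If $\eta(t)\notin\{0,1\}$, then for $s$ near $t$ the right side is at most a constant times $D(s,t)$, which tends to zero by Lemma~\ref{lem:chain}. If $\eta(t)\in\{0,1\}$, we use that the segment lies in the union of two rays. Its mass is then at most $2\Lambda_{\nu_h}(\eta([s,t]))$, which tends to zero by Step 2. Finally, $L_t$ is bounded by each of $\Lambda_{\nu_h}(\eta([t,\infty)))$ and $\Lambda_{\nu_h}(\eta((-\infty,t]))$. By Step 2 again, $L_t\to0$ as $t\to\pm\infty$. The proof for $R$ is the same.
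\end{proof}

\subsection{Summary of the two reconstructions}

Both procedures are explicit once $\gamma$ and $\kappa$ are known.

\begin{enumerate}
\item \textbf{From $(\mcl W^L,\mcl W^R)$ to the decorated surface.} Embed each piece in $\HH$ and compute the limit of the measures \eqref{eq:Theta}. Identify the boundary points which are at equal length from $0$, and solve the resulting welding problem. If $\kappa<4$ and $\kappa\ne\gamma^2$, the test \eqref{eq:test} can replace the marked point.

\item \textbf{From $Z$ to the decorated sphere.} Identify $s<t$ whenever $L_s=L_t=\inf_{[s,t]}L$, or the same holds for $R$. Pass to the smallest closed equivalence relation containing these pairs, and apply the Tutte embedding procedure of \cite{BG}. Of the two mirror images obtained, keep the one in which $L$ codes the tree on the left of the curve.
\end{enumerate}

\begin{thebibliography}{GMS21}

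\bibitem[AG23]{AG} M.~Ang and E.~Gwynne. Cutting $\gamma$-Liouville quantum gravity by Schramm--Loewner evolution for $\kappa\notin\{\gamma^2,16/\gamma^2\}$. arXiv:2310.11455.

\bibitem[AHS17]{AHS} J.~Aru, Y.~Huang, and X.~Sun. Two perspectives of the 2D unit area quantum sphere and their equivalence. \emph{Comm. Math. Phys.}, 356:261--283, 2017.

\bibitem[Ben18]{Ben} S.~Benoist. Natural parametrization of SLE: the Gaussian free field point of view. \emph{Electron. J. Probab.}, 23, 2018.

\bibitem[Ber17]{Ber} N.~Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.}, 22, 2017.

\bibitem[BG24]{BG} J.~Borga and E.~Gwynne. Reconstructing SLE-decorated Liouville quantum gravity surfaces from random permutons. arXiv:2409.15494.

\bibitem[BGS22]{BGS} J.~Borga, E.~Gwynne, and X.~Sun. Permutons, meanders, and SLE-decorated Liouville quantum gravity. arXiv:2207.02319.

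\bibitem[BP24]{BP} N.~Berestycki and E.~Powell. \emph{Gaussian free field and Liouville quantum gravity}. Cambridge University Press. arXiv:2404.16642.

\bibitem[DMS21]{DMS} B.~Duplantier, J.~Miller, and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque}, 427, 2021.

\bibitem[Dup04]{Dup} B.~Duplantier. Conformal fractal geometry and boundary quantum gravity. In \emph{Proc. Sympos. Pure Math.} 72, Part 2. Amer. Math. Soc., 2004.

\bibitem[GHM20]{GHM} E.~Gwynne, N.~Holden, and J.~Miller. An almost sure KPZ relation for SLE and Brownian motion. \emph{Ann. Probab.}, 48:527--573, 2020.

\bibitem[GHS23]{GHS} E.~Gwynne, N.~Holden, and X.~Sun. Mating of trees for random planar maps and Liouville quantum gravity: a survey. \emph{Panor. Synth\`eses}, 59:41--120, 2023. arXiv:1910.04713.

\bibitem[GMS21]{GMS} E.~Gwynne, J.~Miller, and S.~Sheffield. The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity. \emph{Ann. Probab.}, 49:1677--1717, 2021.

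\bibitem[HP21]{HP} N.~Holden and E.~Powell. Conformal welding for critical Liouville quantum gravity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.

\bibitem[HS18]{HS} N.~Holden and X.~Sun. SLE as a mating of trees in Euclidean geometry. \emph{Comm. Math. Phys.}, 364, 2018. arXiv:1610.05272.

\bibitem[HY22]{HY} N.~Holden and Y.~Yuan. Regularity of the Schramm--Loewner evolution: up-to-constant variation and modulus of continuity. arXiv:2211.15609.

\bibitem[JS00]{JS} P.~W. Jones and S.~K. Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.}, 38:263--279, 2000.

\bibitem[KMS22]{KMS} K.~Kavvadias, J.~Miller, and L.~Schoug. Conformal removability of SLE$_4$. arXiv:2209.10532.

\bibitem[LR15]{LR} G.~F. Lawler and M.~A. Rezaei. Minkowski content and natural parameterization for the Schramm--Loewner evolution. \emph{Ann. Probab.}, 43, 2015. arXiv:1211.4146.

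\bibitem[MS17]{IG4} J.~Miller and S.~Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. \emph{Probab. Theory Related Fields}, 169:729--869, 2017.

\bibitem[MS19]{MS19} J.~Miller and S.~Sheffield. Liouville quantum gravity spheres as matings of finite-diameter trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 55:1712--1750, 2019.

\bibitem[PS24]{PS} E.~Powell and A.~Sep\'ulveda. An elementary approach to quantum length of SLE. arXiv:2403.03902.

\bibitem[RS05]{RS} S.~Rohde and O.~Schramm. Basic properties of SLE. \emph{Ann. of Math.}, 161:883--924, 2005.

\bibitem[RZ17]{RZ} M.~A. Rezaei and D.~Zhan. Higher moments of the natural parameterization for SLE curves. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 53, 2017. arXiv:1412.3700.

\bibitem[She16]{She16} S.~Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.}, 44, 2016. arXiv:1012.4797.

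\bibitem[Zha19]{Zhan} D.~Zhan. Optimal H\"older continuity and dimension properties for SLE with Minkowski content parametrization. \emph{Probab. Theory Related Fields}, 175, 2019. arXiv:1706.05603.

\end{thebibliography}

\end{document}
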